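\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\hg}{\hat{g}}

\begin{document}

\title[The Toroidal Penrose Inequality]{The Sharp Penrose Inequality and the Positive Energy Theorem for Initial Data Sets With Toroidal Infinity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a sharp lower bound for the energy of a 3-dimensional initial data set with incompressible toroidal infinity and weakly trapped boundary, in terms of the least area needed to enclose the boundary. The cosmological constant may take any value in $[-3,0]$. For time-symmetric data the bound is the conjectured Penrose inequality for toroidal Kottler black holes. For vanishing cosmological constant it is the positive energy theorem of Alaee-Hung-Khuri, now without their homological hypothesis or any restriction on the genus of the boundary. When the cosmological constant is negative, the proof tiles a large sphere with copies of the toroidal data and applies the recent anti-de Sitter Penrose inequality for spherical infinity.
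\end{abstract}

\maketitle

\section{Introduction}\label{sec1}

Lower bounds for the energy of asymptotically hyperbolic initial data are now well understood when conformal infinity is a sphere. The hyperboloidal positive mass theorem holds in all dimensions \cite{HKLZ}, and in dimension 3 the sharp Penrose inequality with negative cosmological constant has recently been obtained in \cite{OAI}. The picture for toroidal infinity is less complete. The Horowitz-Myers geon \cite{HM} has negative energy, so positivity requires a topological hypothesis. Under such hypotheses Alaee-Hung-Khuri \cite{AHK} proved a positive energy theorem, together with a Penrose-type inequality whose constant depends on the data. The sharp Penrose inequality, proposed by Gibbons \cite{Gibbons} and Chru\'sciel-Simon \cite{CS}, has to our knowledge remained open in genus one even for time-symmetric data. In this paper we prove a single inequality which contains both it and the positive energy theorem.

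Throughout, $(M,g,k)$ is a smooth, connected, orientable 3-dimensional initial data set with compact and possibly empty boundary. We write
\begin{equation}
2\mu=R_g+(\Tr_g k)^2-|k|_g^2,\qquad J=\Div_g\big(k-(\Tr_g k)g\big).
\end{equation}
The null expansions of a surface $\Sigma$ are $\theta_\pm=H\pm\Tr_\Sigma k$, where $H$ is the mean curvature for the unit normal $\nu$ pointing towards infinity. The surface is \emph{weakly outer trapped} if $\theta_+\leq0$, and \emph{weakly inner trapped} if $\theta_-\leq 0$.

Let $\hg$ be a flat metric on $T^2$ with area $|T^2|$, let $b=r^{-2}dr^2+r^2\hg$, and let $\lambda\in[0,1]$. A tensor is $O_j(r^{-3})$, respectively $o_j(r^{-3})$, if its $b$-covariant derivatives of order at most $j$ have $b$-norm $O(r^{-3})$, respectively $o(r^{-3})$. We say that the data have \emph{toroidal infinity of slope $\lambda$} if $M$ has an end $(1,\infty)\times T^2$ on which
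\begin{equation}\label{asym}
g=b+r^{-1}\bm+o_2(r^{-3}),\qquad k+\lambda g=r^{-1}\bp+r^{-5}\bq\, dr^2+o_1(r^{-3}),
\end{equation}
and the regions $M_s=M\setminus\{r>s\}$ are compact. Here $\bm,\bp$ are smooth symmetric 2-tensors and $\bq$ is a smooth function on $T^2$. The total energy is
\begin{equation}
E=\frac{1}{|T^2|}\int_{T^2}\Tr_{\hg}(3\bm-2\lambda\bp)\,dA_{\hg}.
\end{equation}
The natural energy condition for these asymptotics is the dominant energy condition with cosmological constant $\Lambda=-3(1-\lambda^2)$, namely
\begin{equation}\label{dec}
\mu-|J|_g\geq-3(1-\lambda^2).
\end{equation}
The asymptotically hyperboloidal data of \cite{AHK} have $\lambda=1$, while $\lambda=0$ gives asymptotically anti-de Sitter data.

We call the end \emph{incompressible} if $\pi_1(T^2)\to\pi_1(M)$ is injective. The \emph{minimum enclosing area} $\A$ is the infimum of $|\partial D|$ over connected closed smooth domains $D\subset M$ which contain $\{r>s\}$ for some $s$. Any part of $\partial D$ lying in $\partial M$ is counted. Thus $\A=|\partial M|$ when the boundary is outer-minimizing.

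\begin{theorem}\label{main}
Let $(M,g,k)$ have incompressible toroidal infinity of slope $\lambda\in[0,1]$ and satisfy \eqref{dec}. If $\partial M$ is weakly outer trapped, then
\begin{equation}\label{mainineq}
E\geq 2(1-\lambda^2)\left(\frac{\A}{|T^2|}\right)^{3/2}.
\end{equation}
When $\lambda=1$, the conclusion $E\geq0$ holds as soon as each component of $\partial M$ is either weakly outer trapped or weakly inner trapped. For every $\lambda$, equality in \eqref{mainineq} is attained by a slice with Kottler metric.
\end{theorem}

The case $\lambda=1$ contains \cite[Theorem 1.1]{AHK}. That theorem requires a map $M\to T^2$ whose restriction to a coordinate torus is homotopic to the identity, a condition which implies incompressibility. It also requires that $H_2(M,\partial M;\mathbb{Z})=0$ and that the inner trapped components be spheres. None of these three hypotheses is needed here. Incompressibility cannot be omitted, as the geon shows.

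For $\lambda<1$ the theorem gives a positive lower bound. Taking $k=-\lambda g$ produces the following purely Riemannian statement. The mass $m=E/4$ is normalized to agree with the parameter of the Kottler metric $(r^2-2m/r)^{-1}dr^2+r^2\hg$.

\begin{corollary}\label{riem}
Suppose that $(M,g)$ has an incompressible end on which $g$ satisfies \eqref{asym}, that $R_g\geq-6$, and that $H\leq2\lambda$ on $\partial M$ for some $\lambda\in[0,1]$. Then $m\geq\frac12(1-\lambda^2)(\A/|T^2|)^{3/2}$. In particular, if $\partial M$ is an outer-minimizing minimal surface with any number of components, then
\begin{equation}\label{RPI}
m\geq\frac12\left(\frac{|\partial M|}{|T^2|}\right)^{3/2}.
\end{equation}
\end{corollary}

There is also a quantitative gain within the hyperboloidal class of \cite{AHK}. It applies, for instance, to all data of constant mean curvature in that class.

\begin{corollary}\label{cmc}
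Let $(M,g,k)$ have incompressible toroidal infinity of slope $1$ with $\bq=0$. Suppose that $\mu\geq|J|_g$ and $\Tr_g k\geq-3$. If $\theta_+\leq-\vartheta$ on $\partial M$ for some $\vartheta\in[0,2]$, then
\begin{equation}
E\geq\frac{\vartheta(4-\vartheta)}{2}\left(\frac{\A}{|T^2|}\right)^{3/2}.
\end{equation}
\end{corollary}

Earlier results on \eqref{RPI} cover special cases. De Lima-Gir\~ao \cite{dLG} and Ge-Wang-Wu-Xia \cite{GWWX} treat graphs, and Harvie-Wang \cite{HW} study static metrics. The inequality of Lee-Neves \cite{LN} concerns nonpositive mass, and so does not reach toroidal black holes. The bound of \cite[Theorem 1.3]{AHK} recovers half of the energy of the Kottler metric, see Section \ref{sec7}. Positivity for toroidal ends, and the related rigidity, have been studied in \cite{CGNP,EGM} and more recently by Galloway-Tsang \cite{GT} and Chai-Chen-Pyo \cite{CCP}. The Horowitz-Myers conjecture, which gives a negative lower bound allowing for compressible ends, was proved by Brendle-Hung \cite{BH}.

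Our proof for $\lambda<1$ relies on the following theorem. It comes from a recent preprint, and we use it without reproving it. The case $\lambda=1$ does not depend on it. Let $\sigma$ be the unit round metric on $S^2\subset\mathbb{R}^3$, with coordinate functions $y_j$, and set $b_S=(1+\varrho^2)^{-1}d\varrho^2+\varrho^2\sigma$. With $e=g-b_S$, $V_0=\sqrt{1+\varrho^2}$, and $V_j=\varrho y_j$, define
\begin{equation}\label{flux}
p_j=\lim_{s\to\infty}\frac{1}{16\pi}\int_{\{\varrho=s\}}\big(V_j(\Div e-d\Tr e)+(\Tr e)dV_j-e(\nabla V_j,\cdot)\big)(\nu)\,dA
\end{equation}
for $j=0,\dots,3$, where all operations refer to $b_S$.

\begin{theorem}[{OpenAI \cite[Theorem 1.1]{OAI}}]\label{sph}
Let $(W,g,k)$ be a smooth, complete, connected, orientable 3-dimensional initial data set with nonempty compact boundary and one end, diffeomorphic to $(\varrho_0,\infty)\times S^2$. Assume that $g-b_S$ and $k$ decay like $\varrho^{-\tau}$ in $C^{2,\alpha}$ and $C^{1,\alpha}$ respectively, for some $\tau\in(3/2,3)$ and $\alpha\in(0,1)$. Assume that $\mu-|J|_g\geq-3$, that $\varrho(\mu+3+|J|_g+|k|_g^2)$ is integrable on the end, and that $\theta_+\leq0$ on $\partial W$. If $p_0>|\vec p\,|$, where $\vec p=(p_1,p_2,p_3)$, then
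\begin{equation}
\sqrt{p_0^2-|\vec p\,|^2}\geq\frac12\left(\frac{\A(W)}{4\pi}\right)^{1/2}+\frac12\left(\frac{\A(W)}{4\pi}\right)^{3/2}.
\end{equation}
There is no restriction on the topology of $W$ or $\partial W$.
\end{theorem}

It is a familiar fact that planar black holes are limits of large spherical ones \cite{Witten2}. The main point of this paper is to carry out this limit for arbitrary data. We unroll the torus and cover most of a sphere of radius $L$ with pieces of the resulting periodic data. The pieces do not fit together, and cutting them out creates new boundary. We show that this boundary can be made trapped without decreasing areas, at a cost in energy proportional to the uncovered part of the sphere. This step uses a form of the shielding principle of Lesourd-Unger-Yau \cite{LUY}, with a modification of $k$ in the spirit of \cite{AM}. Inequality \eqref{mainineq} then emerges from the terms of order $L^3$ in Theorem \ref{sph}. Since it is obtained as a limit, the method does not classify the case of equality, and we leave that question open.

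For $\lambda=1$ we use Witten's argument \cite{Witten1} with the boundary conditions of Gibbons-Hawking-Horowitz-Perry \cite{GHHP}. That this argument applies to a toroidal end with a compatible spin structure is known, see \cite{CMT} for the anti-de Sitter setting. The additional observation here is that incompressibility supplies such a structure on a finite cover.

The finite cover is constructed in Section \ref{sec2}, and the spinorial identity is recalled in Section \ref{sec3}. Section \ref{sec4} puts the end into a normal form, and Section \ref{sec5} contains the tiling construction. Theorem \ref{main} and its corollaries are proved in Section \ref{sec6}, except for sharpness, which is verified in Section \ref{sec7}.

\section{The Topology of the End}\label{sec2}

The aim of this section is to replace incompressibility by the existence of a map onto the torus, without changing the energy or weakening \eqref{mainineq}. By a \emph{test function} we mean a smooth function on $M$ which vanishes near $\partial M$ and equals 1 outside a compact set. Then
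\begin{equation}\label{coarea}
\A=\inf\left\{\int_M|\nabla f|\,dV \;:\; f\text{ is a test function}\right\}.
\end{equation}
Indeed, the coarea formula, applied to the unbounded components of $\{f\geq t\}$ for $0<t<1$, shows that each integral is at least $\A$. Conversely, given $D$ one lets $f$ rise from 0 to 1 in a thin collar of $\partial D$ inside $D$. In particular it suffices to use functions with values in $[0,1]$. The coarea formula also shows that if $g_1\geq c\,g_2$, then the integral in \eqref{coarea} for $g_1$ is at least $c$ times that for $g_2$.

Following Agol \cite{Agol}, a group $G_0$ is called \emph{RFRS} if it has a descending chain of finite index normal subgroups $G_i$, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\mathbb{Q})$. The next result is due to Agol, Wise, Liu, and Przytycki-Wise; see \cite{AFW} and \cite[Theorem 3.1]{FST}.

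\begin{theorem}\label{rfrs}
The fundamental group of a compact, orientable, irreducible 3-manifold whose boundary is a nonempty union of tori has an RFRS subgroup of finite index.
\end{theorem}

The group-theoretic part of the following proof is a standard use of this property.

\begin{proposition}\label{cover}
Let $(M,g,k)$ have incompressible toroidal infinity. Then there is an initial data set $M'$, contained in a finite cover of $(M,g,k)$, which has toroidal infinity $T'$ of the same slope and the same energy, and for which the following hold.
\begin{enumerate}
\item Each component of $\partial M'$ either covers a component of $\partial M$ or has $\theta_+<0$.
\item $\A(M')/|T'|\geq\A(M)/|T^2|$.
\item There is a smooth map $\rho:M'\to T'$ which is the coordinate projection for large $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P=\pi_1(T^2)\subset\pi_1(M)$. Double $M_2$ along $\partial M$, or leave it unchanged if $\partial M=\varnothing$. The resulting manifold $N$ has toroidal boundary and retracts onto $M_2$, so $P$ injects into $\pi_1(N)$. Let $N_1$ be the prime summand of $N$ containing the torus $\{r=2\}$. It has nonempty boundary and is therefore irreducible. Since $P$ lies in the free factor $\pi_1(N_1)$ of $\pi_1(N)$, we obtain a homomorphism $\alpha:\pi_1(M)\to\pi_1(N_1)$ which is injective on $P$.

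Let $G_0\supset G_1\supset\cdots$ be the chain in $\pi_1(N_1)$ provided by Theorem \ref{rfrs}, and set $P_i=P\cap\alpha^{-1}(G_i)$. The kernels of the maps
\[
P\otimes\mathbb{Q}=P_i\otimes\mathbb{Q}\to H_1(G_i;\mathbb{Q})
\]
form a decreasing sequence of subspaces, so they equal a fixed subspace $V$ for $i\geq i_0$. If $\gamma\in V\cap P_{i_0}$, then by induction $\alpha(\gamma)\in G_i$ for all $i\geq i_0$, and hence $\gamma$ is trivial. Thus $V=0$. It follows that there is a homomorphism $\phi:\alpha^{-1}(G_{i_0})\to\mathbb{Z}^2$ which is injective on $P_{i_0}$. The subgroup $\Pi=\phi^{-1}(\phi(P_{i_0}))$ has finite index in $\pi_1(M)$, meets $P$ in $P_{i_0}$, and retracts onto $P_{i_0}$.

The cover corresponding to $\Pi$ has an end $(1,\infty)\times T'$ with $\pi_1(T')=P_{i_0}$. Let $d$ be the degree of $T'\to T^2$. Define $M'$ by removing $\{r>s\}$ from each of the other ends. The new boundary tori have $\theta_+=-2-2\lambda+o(1)$ as $s\to\infty$, which gives (1). The energy is an average over the torus and is unchanged. Since $T'$ is aspherical, the retraction is induced by a map $M'\to T'$. On the end this map is homotopic to the projection, which gives (3).

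Finally, let $f$ be a test function on $M'$, extended by zero to the cover. The sum of $d^{-1}f$ over the fibers is a test function $F$ on $M$, and $\int|\nabla F|\leq d^{-1}\int|\nabla f|$. Since $|T'|=d|T^2|$, this proves (2).
\end{proof}

\section{A Spinorial Integral Identity}\label{sec3}

We recall the identity behind Witten's argument, keeping track of the boundary terms. Let $(\Omega,g,k)$ be a compact 3-dimensional initial data set with a spin structure and spinor bundle $S$. On $S\oplus S$ define $X\cdot(\psi_1,\psi_2)=(X\psi_1,-X\psi_2)$ and $e_0(\psi_1,\psi_2)=(\psi_2,\psi_1)$. Then $e_0$ is a parallel Hermitian involution which anticommutes with Clifford multiplication. Set
\[
\bar\nabla_X=\nabla_X+\tfrac12k(X)\cdot e_0,\qquad \bar D=\sum_ie_i\cdot\bar\nabla_{e_i}=D-\tfrac12(\Tr_gk)e_0.
\]
Let $\bn$ be the outer unit normal of $\partial\Omega$, with mean curvature $H_{\bn}$. Let $\psi_\pm$ be the components of $\psi|_{\partial\Omega}$ in the $\pm1$ eigenspaces of the Hermitian involution $\bn\cdot e_0$. The intrinsic spin connection of the boundary is $\nabla^\partial_X=\nabla_X+\frac12(\nabla_X\bn)\cdot\bn\cdot$. With $\omega$ the tangential part of $k(\bn)$ and $e_1,e_2$ a tangential orthonormal frame, define
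\[
\mathcal{D}=\sum_{a=1}^2\bn\cdot e_a\cdot\nabla^\partial_{e_a}+\tfrac12\,\omega\cdot e_0.
\]

\begin{proposition}\label{witten}
Every smooth section $\psi$ satisfies
\begin{align}\label{wid}
\begin{split}
&\int_\Omega\Big(|\bar\nabla\psi|^2-|\bar D\psi|^2+\tfrac12\langle(\mu+J\cdot e_0)\psi,\psi\rangle\Big)dV\\
&=\int_{\partial\Omega}\Big(2\operatorname{Re}\langle\mathcal{D}\psi_+,\psi_-\rangle-\tfrac12(H_{\bn}+\Tr_{\partial\Omega}k)|\psi_+|^2-\tfrac12(H_{\bn}-\Tr_{\partial\Omega}k)|\psi_-|^2\Big)dA.
\end{split}
\end{align}
\end{proposition}

\begin{proof}
We have $\bar D^2=D^2-\frac12\nabla(\Tr_gk)\cdot e_0+\frac14(\Tr_gk)^2$ and $\bar\nabla^*\bar\nabla=\nabla^*\nabla-\frac12(\Div k)\cdot e_0+\frac14|k|^2$. The Lichnerowicz formula then gives $\bar D^2=\bar\nabla^*\bar\nabla+\frac12(\mu+J\cdot e_0)$. Integration by parts shows that the left side of \eqref{wid} is the boundary integral of $\langle(\bar\nabla_{\bn}+\bn\cdot\bar D)\psi,\psi\rangle$. Moreover
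\[
\bar\nabla_{\bn}+\bn\cdot\bar D=\sum_a\bn\cdot e_a\cdot\bar\nabla_{e_a}=\mathcal{D}-\tfrac12H_{\bn}-\tfrac12(\Tr_{\partial\Omega}k)\,\bn\cdot e_0.
\]
The result follows because $\mathcal{D}$ is formally self-adjoint and anticommutes with $\bn\cdot e_0$.
\end{proof}

We will also use the standard fact that imposing one of the conditions $\psi_+=0$, $\psi_-=0$ on each boundary component defines a self-adjoint elliptic boundary value problem for $\bar D$, see \cite{BB,BC}.

\section{A Normal Form for the End}\label{sec4}

In this section $\lambda<1$ and $\kappa=\sqrt{1-\lambda^2}$. We deform the data so that $k$ has compact support, the end is explicit, and the energy and trapping conditions are strict. The model ends are of the quasi-spherical type introduced by Bartnik \cite{Bartnik}.

\begin{lemma}\label{model}
Let $(\Sigma,\gamma)$ be a surface of constant Gauss curvature $K$, let $\kappa_*$ be a constant, and let $\beta,w$ be functions of $(r,x)$, $x\in\Sigma$. Suppose that $N^{-2}=K+r^2(\kappa_*^2+\beta^2)-2w/r$ is positive, and set
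\[
g_*=N^2dr^2+r^2\gamma,\qquad k_*=-\partial_r(r\beta)N^2dr^2-\beta r^2\gamma.
\]
Then
\begin{equation}\label{modelmu}
\mu=-3\kappa_*^2+\frac{2\partial_rw}{r^2}-\frac{\Delta_\gamma N}{r^2N},\qquad J=d_x(2\beta+r\partial_r\beta)+r\partial_r\beta\,d_x\log N.
\end{equation}
\end{lemma}

\begin{proof}
The level sets of $r$ are umbilic with $H=2/(rN)$. The Gauss and Riccati equations give
\[
\tfrac12R_{g_*}=r^{-2}\big(K-\partial_r(rN^{-2})-N^{-1}\Delta_\gamma N\big),
\]
while $\frac12((\Tr k_*)^2-|k_*|^2)=r^{-2}\partial_r(r^3\beta^2)$. This yields $\mu$. For $J$, write $k_*=-\beta g_*-r\partial_r\beta\,\nu\otimes\nu$, and use $\Div\nu=H$ together with $(\nabla_\nu\nu)^\flat=-d_x\log N$. The radial terms cancel and the tangential terms are as stated.
\end{proof}

If $e=g-b=O_2(r^{-3})$ and $\ell=k+\lambda g=O_1(r^{-3})$, then linearizing the constraints at $(b,-\lambda b)$ gives
\begin{align}\label{lin}
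\begin{split}
\mu&=-3\kappa^2+\tfrac12(\Div\Div e-\Delta\Tr e+2\Tr e)-2\lambda\Tr\ell+O(r^{-6}),\\
J&=\Div\ell-d\Tr\ell+O(r^{-6}),
\end{split}
\end{align}
with all operations taken with respect to $b$.

\begin{lemma}\label{trace}
If $\lambda<1$ and \eqref{asym}, \eqref{dec} hold, then $\bq=-\Tr_{\hg}\bp$.
\end{lemma}

\begin{proof}
Put $f=r^{-3}\Tr_{\hg}\bm$ and $s=\bq+\Tr_{\hg}\bp$. Up to errors $o(r^{-3})$, we have $\Tr e=f$, $\Delta\Tr e=3f$, and $\Div\Div e=f$. Likewise $\Tr\ell=sr^{-3}$, $(\Div\ell)(\nu)=-sr^{-3}$, and $\nu(\Tr\ell)=-3sr^{-3}$. Hence $\mu+3\kappa^2=-2\lambda sr^{-3}+o(r^{-3})$ and $J(\nu)=2sr^{-3}+o(r^{-3})$. The energy condition forces $-\lambda s\geq|s|$, so $s=0$.
\end{proof}

\begin{definition}\label{nf}
An initial data set is in \emph{normal form with mass $\bar m$} if $\mu-|J|_g>-3$ everywhere, $\theta_+<0$ on the boundary, and for large $r$
\[
k=0,\qquad g=\left(r^2-\frac{2m(x)}{r}+\frac{2c}{r^2}\right)^{-1}dr^2+r^2\hg.
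\]
Here $c>0$ is a constant and $m\in C^\infty(T^2)$ has mean value $\bar m$.
\end{definition}

\begin{proposition}\label{normal}
Let $(M,g,k)$ have toroidal infinity of slope $\lambda<1$, satisfy \eqref{dec}, and have $\theta_+\leq0$ on $\partial M$. Let $E'>E$. Then there is a sequence of data on $M$ in normal form, with the same projection of the end onto $(T^2,\hg)$, whose masses and minimum enclosing areas satisfy
\[
\bar m_j\to\tfrac14\kappa E',\qquad\liminf_{j\to\infty}\A_j\geq\kappa^2\A.
\]
\end{proposition}

\begin{proof}
Replace $r$ by $r+\frac14r^{-2}\Tr_{\hg}\bm$. The expansion of $k+\lambda g$ keeps its form, and that of the metric becomes
\begin{equation}\label{arearad}
g=b+\tfrac32(\Tr_{\hg}\bm)r^{-5}dr^2+r^{-1}\mathring{\bm}+o_2(r^{-3}),
\end{equation}
where a ring denotes the trace-free part. Fix a smooth function $\chi:\mathbb{R}\to[0,1]$ equal to 1 on $(-\infty,1]$ and to 0 on $[2,\infty)$. Fix also a smooth function $Z$ on $(0,\infty)$ with $Z'>0$, such that $Z(s)=s^3/2$ for $s\leq2$ and $Z(s)=5-1/s$ for $s\geq4$. Put $\eta=(E'-E)/20$ and $w_0=\frac14\Tr_{\hg}(3\bm-2\lambda\bp)$. For large $R$, let $(g_*,k_*)$ be the data of Lemma \ref{model} on $\{r\geq R\}$ with $\gamma=\hg$ and
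\[
\kappa_*^2=\kappa^2+\eta R^{-3},\qquad w=w_0+\eta Z(r/R),\qquad\beta=\chi\Big(\frac{r}{2R}\Big)\Big(\lambda-\frac{\Tr_{\hg}\bp}{2r^3}\Big).
\]
Constants below are independent of $R$. We have $N^{-2}\geq\frac12\kappa^2r^2$, and the first two $x$-derivatives of $\beta$, $r\partial_r\beta$, and $\log N$ are $O(r^{-3})$. Since $s^2Z'(s)$ has a positive lower bound on $[1,\infty)$, formula \eqref{modelmu} gives
\begin{equation}\label{margin}
\mu_*-|J_*|+3\kappa_*^2\geq(c_0\eta R-C)r^{-4}\qquad\text{for }r\geq R,
\end{equation}
with $c_0>0$.

On $R\leq r\leq2R$ the terms involving $\eta$ cancel in $N^{-2}$, leaving $N^{-2}=r^2-\frac32r^{-1}\Tr_{\hg}\bm+O(r^{-4})$. By \eqref{arearad} and Lemma \ref{trace}, on this region
\[
g-g_*=r^{-1}\mathring{\bm}+o_2(r^{-3}),\qquad(k+\lambda g)-(k_*+\lambda g_*)=r^{-1}\mathring{\bp}+o_1(r^{-3}).
\]
Define $(g',k')$ to be $(g,k)$ on $M_R$, and
\[
(g',k')=(g_*,k_*)+\chi(r/R)\,(g-g_*,k-k_*)\qquad\text{for }r\geq R.
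\]
If $\mathbf{t}$ is a trace-free symmetric tensor on $T^2$, then $\chi(r/R)r^{-1}\mathbf{t}$ has zero $b$-trace, divergence of norm $O(r^{-4})$, and double divergence $O(r^{-5})$. Hence by \eqref{lin}, $(\mu',J')$ differs from $(\mu_*,J_*)$ by $o(R^{-3})$ on $R\leq r\leq2R$. This error is dominated by \eqref{margin} for large $R$. On $M_R$ we have $\mu'-|J'|\geq-3\kappa^2>-3\kappa_*^2$. Therefore $\mu'-|J'|>-3\kappa_*^2$ everywhere. Subtracting $fg'$ from $k'$, where $f$ is a small multiple of a cutoff function equal to 1 on $\partial M$, preserves this strict inequality and makes $\theta_+<0$ on $\partial M$.

Since $\kappa_*^2+\beta^2\leq1+CR^{-3}$, we have $N^{-2}\leq(1+CR^{-3})r^2$. Thus $g'\geq(1-CR^{-3})g$ on $M$, after enlarging $C$. Finally, pass to $(\kappa_*^2g',\kappa_*k')$ with radial coordinate $\kappa_*r$. These data are in normal form with $m=\kappa_*(w_0+5\eta)$ and $c=\kappa_*^2\eta R$. Their mass is $\frac14\kappa_*E'$, and their minimum enclosing area is at least $\kappa_*^2(1-CR^{-3})\A$. Now let $R\to\infty$.
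\end{proof}

\section{From Toroidal to Spherical Infinity}\label{sec5}

This section is devoted to the central step of the argument.

\begin{proposition}\label{tile}
Let $(M,g,k)$ be in normal form with mass $\bar m>0$. Suppose that there is a smooth map $\rho:M\to T^2$ which is the coordinate projection for large $r$. Then $\bar m\geq\frac12(\A/|T^2|)^{3/2}$.
\end{proposition}

The construction has two main parameters: a small number $\varepsilon$, which measures the uncovered part of the sphere, and the radius $L$. We will send $L\to\infty$ first and then $\varepsilon\to0$. Constants in $O(\cdot)$ terms involving $L$ may depend on $\varepsilon$. Sets such as $\{r\leq s\}$ are understood to include the part of the manifold lying outside the end.

\subsection{Choices independent of $\varepsilon$ and $L$}

Let $\mathcal{M}$ be the class of metrics
\[
\left(K+r^2-\frac{2\hat m(x)}{r}+\frac{2c}{r^2}\right)^{-1}dr^2+r^2\gamma,
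\]
where $\gamma$ is a metric of constant curvature $K\in[0,1]$ on some surface and $\|\hat m\|_{C^2(\gamma)}\leq2\|m\|_{C^2}+1$. By Lemma \ref{model}, with $k=0$ these satisfy $\mu=-3+2cr^{-4}+O(r^{-5})$ uniformly. Fix $r_0$ so large that for $r\geq r_0$ the formulas of Definition \ref{nf} hold, $\rho$ is the projection, and
\begin{equation}\label{farmargin}
\mu+3\geq cr^{-4}\qquad\text{for every metric in }\mathcal{M}.
\end{equation}
Set $r_1=2r_0$ and $r_2=3r_0$.

\begin{lemma}\label{super}
There is a smooth positive function $\zeta(r)\leq1$, equal to $1$ for $r\leq r_2$ and of the form $\zeta_\infty r^{-3}-\zeta'_\infty r^{-4}$ for large $r$, such that $-\Delta\zeta+3\zeta\geq0$ for every metric in $\mathcal{M}$.
\end{lemma}

\begin{proof}
Let $\Psi_0(t)=1$ for $t\leq0$ and $\Psi_0(t)=4e^{-3t}-3e^{-4t}$ for $t\geq0$. This function is $C^{1,1}$, and $-\Psi_0''-2\Psi_0'+3\Psi_0$ equals $3$ for $t<0$ and $15e^{-4t}$ for $t>0$. Let $\Psi$ be its convolution with a nonnegative mollifier supported in $[0,1]$. Then $\Psi=1$ for $t\leq0$, while for $t\geq0$
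\[
-\Psi''-2\Psi'+3\Psi\geq3e^{-4t},\qquad|\Psi'|+|\Psi''|\leq Ce^{-3t}.
\]
Put $\zeta=\Psi(t)$ with $t=\log(r/r_*)$. For metrics in $\mathcal{M}$ we have $\Delta\zeta=\Psi''+2\Psi'+O(r^{-2})(|\Psi'|+|\Psi''|)$. The error is at most $Cr_*^{-2}e^{-5t}$, so it suffices to take $r_*\geq r_2$ large.
\end{proof}

Next fix a smooth function $\xi_0(r)\in[0,1]$ equal to 1 for $r\leq r_1$ and to 0 for $r\geq r_2$. Set $K_1=\sup_M|\Tr_gk|$, and choose a constant $u_0$ such that
\begin{equation}\label{u0}
u_0^4\geq3+K_1^2,\qquad u_0^2\geq2|\nabla\xi_0|\quad\text{for every metric in }\mathcal{M}.
\end{equation}

\subsection{Tiling the sphere}

Write $(T^2,\hg)=(\mathbb{R}^2,\delta)/\Gamma$. Pulling back $\mathbb{R}^2\to T^2$ by $\rho$ gives a $\Gamma$-cover $\tilde M\to M$ and an equivariant map $x:\tilde M\to\mathbb{R}^2$. On each set $\{r\leq s\}$ the action of $\Gamma$ is cocompact, so there $x$ is proper and has bounded derivatives. We regard $m$ as a periodic function on $\mathbb{R}^2$.

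Let $\varepsilon>0$ be small. By the Vitali covering theorem there are finitely many disjoint closed geodesic discs $U_i\subset S^2$, with normal coordinates $z_i$, and concentric closed discs $D_i^1,\dots,D_i^4$ of strictly increasing radii in the interior of $U_i$, such that
\begin{equation}\label{discs}
(1-\varepsilon)\sigma\leq z_i^*\delta\leq(1+\varepsilon)\sigma\ \text{ on }U_i,\qquad\sum_i|D_i^1|_\sigma\geq4\pi(1-\varepsilon).
\end{equation}
Write $D^j=\bigcup_iD_i^j$. Choose cutoff functions $\varphi_i:S^2\to[0,1]$ supported in the interior of $U_i$ and equal to 1 on $D_i^4$. For large $L$ set
\[
\sigma_L=L^2\sigma,\qquad x_i=Lz_i,\qquad m_L=\bar m+\sum_i\varphi_i\,(m\circ x_i-\bar m).
\]
Then $\|m_L\|_{C^2(\sigma_L)}\leq2\|m\|_{C^2}+1$ for large $L$. By the Riemann-Lebesgue lemma, $m_L\to\bar m$ weakly in $L^2(S^2)$.

Let $X_i\subset\tilde M$ be the preimage under $x$ of the open disc $x_i(\operatorname{int}D_i^4)$. Form a manifold $X$ from $(r_0,\infty)\times S^2$ and disjoint copies of the $X_i$, by using $x_i$ to identify $X_i\cap\{r>r_0\}$ with $(r_0,\infty)\times\operatorname{int}D_i^4$. This manifold is orientable and incomplete, and its boundary comes from $\partial\tilde M$. The projection to $S^2$ extends to a smooth map $y:X\to S^2$, given on $X_i$ by $x_i^{-1}\circ x$.

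Fix a smooth function $\tau(r)\in[0,1]$ which vanishes near $r_0$ and equals 1 for $r\geq r_1$. Define $(\bar g,\bar k)$ on $X$ to be the lift of $(g,k)$ on $\{r\leq r_0\}$. For $r>r_0$ set $\bar k=0$ and
\begin{equation}\label{gbar}
\bar g=\left(\frac{\tau}{L^2}+r^2-\frac{2m_L}{r}+\frac{2c}{r^2}\right)^{-1}dr^2+r^2\Big(\sigma_L+(1-\tau)\sum_i\varphi_i\,(x_i^*\delta-\sigma_L)\Big).
\end{equation}
These data are smooth, because on $X_i$ the two definitions agree near $r=r_0$.

For $r\geq r_1$ the metric $\bar g$ belongs to $\mathcal{M}$. For $r_0<r\leq r_1$, use the coordinates $x_i$ over $U_i$ and normal coordinates for $\sigma_L$ elsewhere. Near each point, $\bar g$ then differs in $C^2$ from a metric of $\mathcal{M}$ with $K=0$ by at most $C\varepsilon+O(L^{-1})$, where $C$ is independent of $\varepsilon$. On $\{r\leq r_0\}$ the data are lifted from the compact set $M_{r_0}$. In view of \eqref{farmargin}, for small $\varepsilon$ and large $L$ there is therefore $\delta_0>0$, independent of $L$, such that
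\begin{equation}\label{coremargin}
\bar\mu-|\bar J|\geq-3+\delta_0\ \text{ on }\{r\leq r_1\},\qquad\bar\theta_+\leq-\delta_0\ \text{ on }\partial X.
\end{equation}
Note also that if $a\in C^\infty(S^2)$ is independent of $L$, then the gradient and Hessian of $a\circ y$ are $O(L^{-1})$ on $\{r\leq r_2\}$.

\subsection{Trapping the new boundary}

We first enlarge the metric over the gaps between the discs. Choose a smooth function $a:S^2\to[0,u_0-1]$ with $a=0$ on $D^1$ and $a=u_0-1$ outside $D^2$. Set
\[
u=1+a(y)\zeta(r)\geq1,\qquad g'=u^4\bar g,\qquad k'=u^2\bar k.
\]

\begin{lemma}\label{conf}
For large $L$ we have $\mu'-|J'|\geq-3$ on $X$, and $\theta'_+<0$ on $\partial X$.
\end{lemma}

\begin{proof}
With derivatives taken in $\bar g$, the transformation laws are
\[
\mu'=u^{-4}\Big(\bar\mu-\frac{4\Delta u}{u}\Big),\qquad J'=u^{-2}\Big(\bar J+\frac{4\bar k(\nabla u,\cdot)}{u}\Big),\qquad\theta_+'=u^{-2}\Big(\bar\theta_++\frac{4\nu(u)}{u}\Big).
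\]
On $\{r\leq r_1\}$ the derivatives of $u$ are $O(L^{-1})$. So \eqref{coremargin} gives $\mu'-|J'|\geq-3u^{-4}\geq-3$ there, as well as $\theta_+'<0$ on $\partial X$.

On $\{r\geq r_1\}$ we have $\bar k=0$, $\nabla a\perp\nabla\zeta$, and $\Delta a=O(L^{-1}r^{-2})$. Using $u^5-u\geq4(u-1)$, \eqref{farmargin}, and Lemma \ref{super}, we find
\begin{align}\label{farconf}
\begin{split}
u^5(\mu'+3)&=(\bar\mu+3)u-4\Delta u+3(u^5-u)\\
&\geq cr^{-4}+4a(-\Delta\zeta+3\zeta)-4\zeta\Delta a\\
&\geq cr^{-4}-O(L^{-1}r^{-5}),
\end{split}
\end{align}
which is positive for large $L$.
\end{proof}

Now we cut. The closed set $\mathcal{C}=\{r\geq r_1\}\cup y^{-1}(D^3)$ has compact intersection with $\{r\leq r_1\}$. Choose a closed smooth domain in $X$ which contains a neighborhood of $\mathcal{C}$ and also has compact intersection with $\{r\leq r_1\}$. For instance, take a regular superlevel set of a cutoff function and round off its corners along $\partial X$. Let $W$ be the component containing $\{r\geq r_1\}$. Then $(W,g')$ is complete and orientable, has one end, and has nonempty compact boundary. Near a point of $\partial W\cap\mathcal{C}$, the boundary $\partial W$ coincides with $\partial X$. We have no control over the geometry of the rest of $\partial W$, and the next lemma needs none.

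\begin{lemma}\label{shield}
For large $L$ there is a tensor $k''$, vanishing for $r\geq r_2$, such that $(W,g',k'')$ satisfies $\mu''-|J''|\geq-3$ and has $\theta_+''<0$ on $\partial W$.
\end{lemma}

\begin{proof}
Choose a smooth function $\xi_1:S^2\to[0,1]$ which vanishes near $D^2$ and equals 1 outside $D^3$. Put $\xi=\xi_1(y)\xi_0(r)$. For $s\in(0,\pi/2)$ define
\[
h=\tan(s\xi),\qquad k''=k'-hg'.
\]
Then
\[
\mu''=\mu'-2h\Tr_{g'}k'+3h^2,\qquad J''=J'+2dh,\qquad\theta_+''=\theta_+'-2h.
\]
Off the support of $\xi$ nothing changes. On that support $u\equiv u_0$, so $\mu'-|J'|\geq-3u_0^{-4}$ and $|\Tr_{g'}k'|\leq K_1u_0^{-2}$. By \eqref{u0} we also have $|\nabla\xi|_{g'}\leq\frac12+O(L^{-1})\leq\frac2\pi$ there. Hence $|\nabla h|_{g'}\leq1+h^2$ for every $s$, and
\[
\mu''-|J''|+3\geq1-3u_0^{-4}-2hK_1u_0^{-2}+h^2\geq1-(3+K_1^2)u_0^{-4}\geq0.
\]
On $\partial W\cap\mathcal{C}$ we have $\theta''_+\leq\theta'_+<0$ by Lemma \ref{conf}. On $\partial W\setminus\mathcal{C}$ we have $\xi=1$, so $\theta_+''=\theta_+'-2\tan s$. Since $\partial W$ is compact, this is negative once $s$ is close enough to $\pi/2$.
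\end{proof}

\subsection{Energy and enclosing area}

\begin{lemma}\label{mass}
For large $L$, the data $(W,g',k'')$ satisfy all hypotheses of Theorem \ref{sph}, and
\[
\lim_{L\to\infty}L^{-3}p_0\leq\bar m+8\zeta_\infty u_0\varepsilon.
\]
\end{lemma}

\begin{proof}
Fix $L$ and put $\varrho=Lr$. For $r\geq r_1$,
\[
g'=u^4\left[\Big(1+\varrho^2-\frac{2L^3m_L}{\varrho}+\frac{2cL^4}{\varrho^2}\Big)^{-1}d\varrho^2+\varrho^2\sigma\right].
\]
Therefore
\[
g'-b_S=L^3\varrho^{-3}\big(2m_L\,\nu\otimes\nu+4\zeta_\infty a\,b_S\big)+O(\varrho^{-4}),
\]
with the same decay for all covariant derivatives. The tensor $k''$ has compact support. The first line of \eqref{farconf} shows that $\mu''+3=O(\varrho^{-4})$, and $dV$ is comparable to $\varrho\,d\varrho\,dA_\sigma$. So the decay and integrability hypotheses hold. The energy and trapping conditions are Lemma \ref{shield}.

Let $f$ be a multiple of $\varrho^{-3}$ by a function on $S^2$. To leading order, the integrand of \eqref{flux} is $2fV_j$ for $e=f\,\nu\otimes\nu$, and $8fV_j$ for $e=fb_S$. Thus, with $y_0=1$,
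\[
p_j=\frac{L^3}{4\pi}\int_{S^2}(m_L+8\zeta_\infty a)\,y_j\,dA_\sigma,\qquad j=0,\dots,3.
\]
Let $\bar a$ be the mean value of $a$, which is at most $u_0\varepsilon$ by \eqref{discs}. Since $m_L\to\bar m$ weakly, we have $L^{-3}p_0\to\bar m+8\zeta_\infty\bar a$ and $\lim L^{-3}|\vec p\,|\leq8\zeta_\infty\bar a$. As $\bar m>0$, it follows that $p_0>|\vec p\,|$ for large $L$.
\end{proof}

An enclosing surface in $W$ need not be periodic. We bound its area from below by averaging over the lattice.

\begin{lemma}\label{area}
The minimum enclosing area of $(W,g')$ satisfies
\[
\A(W)\geq(1-2\varepsilon)^3\,4\pi L^2\frac{\A}{|T^2|}-O(L).
\]
\end{lemma}

\begin{proof}
Let $f:W\to[0,1]$ be a test function, extended by zero to $X$. By \eqref{discs}, \eqref{gbar}, and $u\geq1$, for large $L$ we have $g'\geq(1-2\varepsilon)g$ on each $X_i$, where $g$ now denotes the lifted metric. The $X_i$ are disjoint, and $\sum_i|z_i(D_i^1)|\geq4\pi(1-\varepsilon)^2$. By \eqref{coarea} it is therefore enough to prove, uniformly in $f$, that
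\begin{equation}\label{patch}
\int_{X_i}|\nabla f|_g\,dV_g\geq L^2|z_i(D_i^1)|\frac{\A}{|T^2|}-O(L).
\end{equation}

Choose a nonnegative $\chi_0\in C_c^\infty(\mathbb{R}^2)$ whose $\Gamma$-translates sum to 1. Let $\phi$ be the sum of those translates which are supported in the disc $x_i(D_i^1)$, and let $n$ be their number. Then $0\leq\phi\leq1$, the $\Gamma$-translates of $\phi$ sum to $n$, and
\[
n=L^2|z_i(D_i^1)|/|T^2|+O(L).
\]
Moreover $d\phi$ is bounded, and is supported within a bounded distance of the circle $x_i(\partial D_i^1)$. Regarding $\phi$ as a function on $\tilde M$ by means of $x$, cocompactness gives $\int_{\{r\leq r_0\}}|\nabla\phi|\,dV=O(L)$.

Define $F$ on $M_{r_0}$ by summing $n^{-1}\phi f$ over the fibers of $\tilde M\to M$. This function is smooth and vanishes near $\partial M$. Interpolating from $F$ to 1 in a thin collar outside $\{r=r_0\}$, we obtain from \eqref{coarea}
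\[
\A\leq\int_{M_{r_0}}|\nabla F|\,dV+\int_{\{r=r_0\}}(1-F)\,dA.
\]
Multiplying by $n$ and unfolding to $X_i$ gives
\[
n\A\leq\int_{\{r\leq r_0\}}\phi|\nabla f|\,dV+O(L)+\int_{\{r=r_0\}}\phi\,(1-f)\,dA.
\]
On $\{r\geq r_0\}$ the function $\phi$ is independent of $r$, and $|\nabla f|\,dV\geq r_0^2|\partial_rf|\,dr\,dx$. Since $f=1$ for large $r$, the last integral is at most $\int_{\{r\geq r_0\}}\phi|\nabla f|\,dV$. This proves \eqref{patch}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{tile}]
Theorem \ref{sph} gives $p_0\geq\frac12(\A(W)/4\pi)^{3/2}$ for large $L$. Divide by $L^3$ and let $L\to\infty$. By Lemmas \ref{mass} and \ref{area},
\[
\bar m+8\zeta_\infty u_0\varepsilon\geq\frac12\left((1-2\varepsilon)^3\frac{\A}{|T^2|}\right)^{3/2}.
\]
The constants $\zeta_\infty$ and $u_0$ were chosen before $\varepsilon$, so we may let $\varepsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{main} and Corollaries \ref{riem}, \ref{cmc}}\label{sec6}

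By Proposition \ref{cover}, in proving Theorem \ref{main} we may assume that there is a smooth map $\rho:M\to T^2$ which is the coordinate projection for large $r$.

\begin{proof}[Proof of Theorem \ref{main} for $\lambda<1$]
The form $\rho^*dA_{\hg}$ is closed and bounded. By Stokes' theorem, $|\int_Mdf\wedge\rho^*dA_{\hg}|=|T^2|$ for every test function $f$. Hence $\A>0$.

Let $E'>\max\{E,0\}$. The data provided by Proposition \ref{normal} eventually have positive mass, so Proposition \ref{tile} applies to them. In the limit we obtain $\frac14\kappa E'\geq\frac12(\kappa^2\A/|T^2|)^{3/2}$, that is,
\[
E'\geq2(1-\lambda^2)\left(\frac{\A}{|T^2|}\right)^{3/2}.
\]
The right side is positive and independent of $E'$. This rules out $E\leq0$, and letting $E'$ decrease to $E$ gives \eqref{mainineq}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $\lambda=1$]
On the coordinate torus $T_r$, the asymptotics \eqref{asym} give
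\begin{equation}\label{thetas}
\theta_+=-\tfrac12r^{-3}\Tr_{\hg}(3\bm-2\bp)+o(r^{-3}),\qquad\theta_-=4+o(1),\qquad|\omega|=o(r^{-3}).
\end{equation}
Let $e_1,e_2$ be the frame on $T_r$ obtained by orthonormalizing a $\hg$-parallel frame. Being an orientable 3-manifold, $M$ is spin. Since $\rho^*$ is a right inverse to the restriction $H^1(M;\mathbb{Z}_2)\to H^1(T_r;\mathbb{Z}_2)$, the spin structure can be chosen so that the frame $(e_1,e_2,\nu)$ lifts to it. Let $\phi$ be a unit section over $T_r$ which has constant components in this frame and satisfies $\nu\cdot e_0\phi=\phi$. The connection form of $T_r$ in the frame $e_1,e_2$ has norm $O(r^{-3})$, and so $|\mathcal{D}\phi|=O(r^{-3})$.

For large $r$, consider on $\Omega=M_r$ the problem
\[
\bar D\psi=0,\qquad\psi_+=\phi\ \text{ on }T_r.
\]
On each weakly outer trapped component of $\partial M$ we impose $\psi_+=0$, and on each remaining component we impose $\psi_-=0$. On $\partial M$ we have $\bn=-\nu$, so the boundary integrand in \eqref{wid} is $\frac12\theta_+|\psi_-|^2$ in the first case and $\frac12\theta_-|\psi_+|^2$ in the second. Both are nonpositive. Since $\mu\geq|J|_g$, any solution satisfies
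\begin{equation}\label{west}
\int_{M_r}|\bar\nabla\psi|^2dV\leq\int_{T_r}\Big(2|\mathcal{D}\phi||\psi_-|-\tfrac12\theta_+|\phi|^2-\tfrac12\theta_-|\psi_-|^2\Big)dA.
\end{equation}
If $\phi$ is replaced by zero, then \eqref{west} and $\theta_->0$ show that $\psi$ is $\bar\nabla$-parallel and vanishes on $T_r$, so $\psi\equiv0$. The homogeneous problem is elliptic and self-adjoint, and hence the inhomogeneous problem has a smooth solution. Completing the square in \eqref{west} now yields
\[
\int_{T_r}\theta_+\,dA\leq\int_{T_r}\frac{4|\mathcal{D}\phi|^2}{\theta_-}\,dA=O(r^{-4}).
\]
By \eqref{thetas}, $r$ times the left side converges to $-\frac12E|T^2|$. Therefore $E\geq0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{riem}]
Take $k=-\lambda g$. Then $J=0$, $\mu=\frac12R_g+3\lambda^2\geq-3(1-\lambda^2)$, and $\theta_+=H-2\lambda\leq0$. Now apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cmc}]
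The case $\vartheta=0$ is part of Theorem \ref{main}. Otherwise put $\lambda=1-\vartheta/2<1$ and $k'=k+\frac12\vartheta g$. Then $k'+\lambda g=k+g$, so $(M,g,k')$ has slope $\lambda$ with the same coefficients $\bm,\bp,\bq$. Furthermore $J'=J$, $\theta'_+=\theta_++\vartheta\leq0$, and
\[
\mu'=\mu+\vartheta\Tr_gk+\tfrac34\vartheta^2\geq\mu-3(1-\lambda^2).
\]
Lemma \ref{trace} gives $\Tr_{\hg}\bp=-\bq=0$, so the two data sets have the same energy. Since $2(1-\lambda^2)=\frac12\vartheta(4-\vartheta)$, the result follows from \eqref{mainineq}.
\end{proof}

\section{Examples}\label{sec7}

We first show that the constant in \eqref{mainineq} is optimal. Let $\lambda\in[0,1]$ and $r_b>0$, and put $2m=(1-\lambda^2)r_b^3$. On $[r_b,\infty)\times T^2$ consider
\[
g=\Big(r^2-\frac{2m}{r}\Big)^{-1}dr^2+r^2\hg,\qquad k=-\lambda g.
\]
The substitution $r=s(1+\frac12ms^{-3})^{2/3}$ gives $g=s^{-2}ds^2+s^2(1+\frac12ms^{-3})^{4/3}\hg$, which is smooth up to the boundary. Thus $\bm=\frac23m\hg$ and $E=4m$. Equality holds in \eqref{dec}, and the boundary has $H=2\lambda$ and $\theta_+=0$. Radial projection onto the boundary does not increase area, so $\A=r_b^2|T^2|$. Hence
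\[
E=2(1-\lambda^2)r_b^3=2(1-\lambda^2)\left(\frac{\A}{|T^2|}\right)^{3/2}.
\]
This completes the proof of Theorem \ref{main}. The same metrics give equality in Corollary \ref{riem}, and also in Corollary \ref{cmc} when paired with $k=-g$ and $\vartheta=2-2\lambda$.

For comparison, take the metric with minimal boundary, $2m=r_b^3$, together with $k=-g$. The Penrose-type inequality of \cite[Theorem 1.3]{AHK} reads $E\geq4(\min\partial_\nu u)|\partial M|/|T^2|$, where $u$ solves $\Delta u=3|\nabla u|$, is constant on the boundary, and is asymptotic to $s$. Here $|\nabla u|=s^3/r^2$, which equals $r_b/4$ on the boundary. That inequality therefore gives $E\geq r_b^3$, whereas \eqref{RPI} gives the exact value $2r_b^3$.

Lastly we comment on the topological hypothesis. The Horowitz-Myers geon is a metric on the open solid torus with $R_g=-6$ and negative mass. With $k=-\lambda g$ it satisfies every hypothesis of Theorem \ref{main} except incompressibility, and it violates \eqref{mainineq}. On the other hand, incompressibility allows many manifolds which \cite{AHK} excludes. One is $([1,\infty)\times T^2)\,\sharp\,(S^1\times S^2)$, for which $H_2(M,\partial M;\mathbb{Z})\neq0$. Another is the complement of a nontrivial knot in $S^3$ with an open ball removed. Its first Betti number is 1, so it admits no map to $T^2$ restricting to a homotopy equivalence on the end.

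\end{document}
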